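\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\title{Skew polynomial construction of graphs\\ with links of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Mat}{Mat}
\newcommand*{\F}{\mathbb{F}}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\tp}{^{\mathsf T}}

\begin{document}
\maketitle

\begin{abstract}
We construct graphs with $\Omega(n^{17/11})$ edges that do not contain the cube with a long diagonal.
More generally, we show that a bipartite graph with a dominating edge has Tur\'an number $O(n^{3/2})$
only if it is $2$-degenerate. The construction makes the graph between the neighborhoods of any two
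adjacent vertices obey the norm argument that gives Ramanujan graphs their large girth.
\\[1ex]\textsc{MSC classes:} 05C35, 05C38, 16S36
\end{abstract}

\section*{Introduction}
Write $\ex(n,H)$ for the largest number of edges in an $n$-vertex graph with no copy of $H$.
For bipartite $H$, the main obstacle to estimating $\ex(n,H)$ is a shortage of constructions that
beat random graphs. Bukh's random algebraic method \cite{bukh,bukh_conlon} supplies them
when $H$ consists of \emph{many} copies of one piece glued along a common set of roots, and it
gives the lower bounds in the recent proof of the rational exponents conjecture \cite{rational}.
It does not reach the oldest problems of the subject, in which the pieces are few.

One of these is Tur\'an's problem on the cube. In 1970 Erd\H{o}s and Simonovits \cite{erdos_simonovits}
bounded the Tur\'an number of the cube by $O(n^{8/5})$, and that exponent has not been improved.
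Their argument finds a larger graph, the cube with an edge joining two opposite vertices, which we denote by $Q^+$.

The argument is general. Given a bipartite graph $F$ with specified parts, form $F^+$ by adding two adjacent vertices,
one joined to all of the first part, and the other to all of the second. The graphs $F^+$ are exactly
the bipartite graphs with a dominating edge. For example, $C_4^+=K_{3,3}$ and $C_6^+=Q^+$.
The \emph{link} of an edge $uv$ in a bipartite graph is the subgraph induced by the neighbors of $u$ and
the neighbors of $v$, other than $u$ and $v$ themselves. Erd\H{o}s and Simonovits count $4$-cycles to find a dense link,
and then look for $F$ in that link. With the bound on even cycles from \cite{bondy_simonovits}, this gives the following.

\begin{theorem}[Erd\H{o}s--Simonovits]\label{thm:upper}
If $F$ is a forest, then $\ex(n,F^+)=O(n^{3/2})$. For each $k\geq 2$ we have
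$\ex(n,C_{2k}^+)=O\bigl(n^{\frac32+\frac1{4k-2}}\bigr)$.
\end{theorem}

Does a cycle in $F$ really raise the exponent above $3/2$? For $C_4$ it does, by Brown's construction \cite{brown}.
For longer cycles, and in particular for $Q^+$, the best exponent that we know of in the literature is $3/2$,
which already follows from $C_4\subset C_{2k}^+$ (see the survey \cite{furedi_simonovits}).
Our main result is that every cycle raises the exponent.

\begin{theorem}\label{thm:main}
Let $k\geq 3$ be odd, and let $q\geq k+3$ be a power of $2$. There is a $q^{2k}$-regular bipartite graph
with $q^{4k-1}$ vertices in each part, in which the link of every edge has girth greater than $2k$.
\end{theorem}

Such a graph contains no $C_{2\ell}^+$ with $\ell\leq k$. Taking the largest $q$ with $2q^{4k-1}\leq n$ and
adding isolated vertices, we obtain
\begin{equation}\label{eq:lower}
  \ex(n,C_{2\ell}^+)=\Omega\bigl(n^{\frac32+\frac1{8k-2}}\bigr)\qquad\text{for }2\leq \ell\leq k,\ k\text{ odd}.
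\end{equation}
So for long cycles the excess of the exponent over $3/2$ is now known to within a factor of $2+o(1)$.
The case $k=3$ reads
\[
  \ex(n,Q^+)=\Omega(n^{17/11}),
\]
where $17/11=1.545\ldots$ is to be compared with $1.6$ in the upper bound.

Erd\H{o}s conjectured that a bipartite graph has Tur\'an number $O(n^{3/2})$ if and only if it is $2$-degenerate.
That is false in general \cite{janzer}, but it is true in the presence of a dominating edge.

\begin{corollary}
For a bipartite graph $F$ the following are equivalent:
\textup{(a)} $F$ is a forest; \textup{(b)} $F^+$ is $2$-degenerate; \textup{(c)} $\ex(n,F^+)=O(n^{3/2})$.
\end{corollary}
\begin{proof}
If $F$ is a forest, then (c) holds by Theorem~\ref{thm:upper}, and (b) follows by repeatedly removing vertices
that have degree at most $1$ in $F$. Otherwise $F^+$ contains some $C_{2\ell}^+$. That graph has minimum degree $3$, so (b) fails,
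and (c) fails by \eqref{eq:lower}.
\end{proof}

These results fall short of the central open problems. We do not determine the exponent of $Q^+$, and we obtain no new
bound for the cube without its diagonal, or for $K_{s,s}$.

The construction combines three known ideas. The first is F\"uredi's way \cite{furedi} of making a $C_4$-free graph denser
by passing to a quotient. We use an additive form of it, as in \cite{livinsky}. The second comes from the rank-metric
codes of Sheekey \cite{sheekey}, which are spaces of skew polynomials of low degree whose first and last coefficients are
tied together. Those codes are designed to contain no matrices of small rank, whereas we go one degree further so as to admit a few.
The third is the use of quaternion norms to bound girth, due to Margulis \cite{margulis} and
Lubotzky--Phillips--Sarnak \cite{lps}, and in function fields to Morgenstern \cite{morgenstern}.
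Our proof of Theorem~\ref{thm:main} needs only basic facts about finite fields.
We begin by showing where two simpler attempts break down.

\section*{Sketch of two constructions that fail}
The graph $C_{2k}^+$ has $2k+2$ vertices and $4k+1$ edges. In a random graph with edge probability $p$, an edge
lies in about $n^{2k}p^{4k}$ copies of it. We can therefore afford to delete the copies only if $p=O(n^{-1/2})$, which yields
$\Theta(n^{3/2})$ edges. The lower bound from the $H$-free process \cite{bohman_keevash} is larger only by a power of $\log n$.

Next, let $K$ be a finite field, and let $U$ be an additive subgroup of $K$. Take two copies of $K\times (K/U)$, and join
$(x,a)$ to $(y,b)$ if $xy\equiv a+b\pmod U$. For $U=0$ this is a standard $C_4$-free graph. In general it has
$\abs{U}^{1/2}n^{3/2}$ edges, where $n$ is the size of a part. Each link is isomorphic to the graph on two copies of $K\setminus\{0\}$
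in which $x$ is joined to $y$ if $xy\in U$. So we would like to find a large $U$ for which this one graph has no short cycles.

There is no such $U$. If $\alpha,\beta,\gamma$ are distinct non-zero elements of $U$, then
\[
  \alpha^{-1},\ \ \alpha\beta,\ \ \beta^{-1},\ \ \beta\gamma,\ \ \gamma^{-1},\ \ \gamma\alpha
\]
is a hexagon in the link.

The hexagon exists because multiplication is commutative. We shall therefore replace the product $xy$ by the rank-one
matrix $xy\tp$, where $x,y\in K^2$. The same hexagon reappears if $U$ contains three non-zero scalar multiples of
a rank-one matrix. This is why we work in characteristic $2$, with a subgroup that is not a vector space over $\F_q$.

\section*{Skew polynomial construction}
Fix $k$ and $q$ as in Theorem~\ref{thm:main}. All rings below have characteristic $2$.
For $a\in\F_{q^2}$ write $\bar a=a^q$. Let $R$ be the ring of polynomials
$a_0+a_1\tau+\dots+a_d\tau^d$ with coefficients in $\F_{q^2}$, multiplied according to the rule
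\[
  \tau a=\bar a\tau .
\]
Degrees add under multiplication, so $R$ has no zero divisors. We denote the constant term of $g\in R$ by $g(0)$,
and the coefficient of $\tau^j$ by $[\tau^j]g$.

Put $T=\tau^2$. The subring $\F_q[T]$ is central, and $R$ is a free module over it. Each $g\in R$ is uniquely of
the form $g=r+s\tau$ with $r,s\in\F_{q^2}[T]$. Letting the bar act on coefficients, define
\[
  g^*=\bar r+s\tau,\qquad N(g)=r\bar r+Ts\bar s .
\]
From $(r+s\tau)(r'+s'\tau)=(rr'+Ts\bar s')+(rs'+s\bar r')\tau$ we see that $(gh)^*=h^*g^*$, and that
$gg^*=g^*g=N(g)=N(g^*)$. Both $N(g)$ and $g+g^*$ lie in $\F_q[T]$. Consequently $N(gh)=N(g)N(h)$, and
\begin{equation}\label{eq:shift}
  N(g+z)=N(g)+z(g+g^*)+z^2\qquad\text{for }z\in\F_q[T].
\end{equation}
The definition of $N$ also shows that the norm of a polynomial of degree at most $d$ in $\tau$ has degree at most $d$ in $T$,
and that its two extreme coefficients are given by
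\begin{equation}\label{eq:ends}
  N(a_0+\dots+a_d\tau^d)=N(a_0)+\dots+N(a_d)T^d .
\end{equation}
Here $N(a)=a^{q+1}$ vanishes only for $a=0$. In particular, $N(g)\neq 0$ whenever $g\neq 0$.

The following standard lemma turns skew polynomials into matrices.

\begin{lemma}\label{lem:matrix}
Let $M\in\F_q[T]$ be irreducible of odd degree $m$, with a root $\omega\neq 0$. There is a surjective
$\F_q$-algebra homomorphism $\pi_M\colon R\to\Mat_2(\F_{q^m})$ with kernel $MR$ that sends $T$ to the scalar $\omega$.
The matrix $\pi_M(g)$ is singular if and only if $M$ divides $N(g)$.
\end{lemma}
\begin{proof}
View $E=\F_{q^{2m}}$ as a plane over $\F_{q^m}$, and let $\varphi(z)=z^{q^m}$. Since $m$ is odd, $E=\F_{q^2}(\omega)$,
and $\varphi(a)=\bar a$ for $a\in\F_{q^2}$. Choose $\theta\in E$ with $\theta\varphi(\theta)=\omega$.
Let $\F_{q^2}$ act on $E$ by multiplication, and let $\tau$ act as $\theta\varphi$. This respects the rule
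$\tau a=\bar a\tau$, and $T$ acts as $\omega$, so it defines $\pi_M$. The image contains the four-dimensional
space $E\oplus E\varphi$, and hence $\pi_M$ is onto. The kernel contains $MR$, and it equals $MR$ because $\abs{R/MR}=q^{4m}$.

If $M\nmid N(g)$, then $\pi_M(g)\pi_M(g^*)$ is a non-zero scalar, so $\pi_M(g)$ is invertible.
If $M\mid N(g)$, then this product is zero. Were $\pi_M(g)$ invertible, we would have $g^*\in MR$, and so $g\in MR$,
which is absurd.
\end{proof}

We apply the lemma to two polynomials. Let $K=\F_{q^k}$, let $\omega$ generate the multiplicative group of $K$, and let
$P\in\F_q[T]$ be the minimal polynomial of $\omega$. The constant term $P(0)$ is the norm of $\omega$, and so it generates the multiplicative
group of $\F_q$. Put
\[
  c=1/P(0),\qquad L=T+c .
\]
Since $c$ has order $q-1>k+1$,
\begin{equation}\label{eq:c}
  c^{k+1}\neq 1 .
\end{equation}
We shall use $\pi_P$ to define the graph, and $\pi_L$ only to analyze it.

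Pick $\xi\in\F_{q^2}\setminus\F_q$, and let
\[
  S=\{\lambda+\lambda^2\xi:\lambda\in\F_q\}.
\]
This is an additive group of order $q$. As $\lambda+\lambda^2\xi=\lambda(1+\lambda\xi)$, no two distinct non-zero elements of $S$
are proportional over $\F_q$. Define the additive group
\[
  W=\bigl\{g\in R:\ \deg g\leq k+1,\ \ g(0)\in S,\ \ [\tau^{k+1}]g=\overline{g(0)}\,\bigr\}.
\]
It has $q^{2k+1}$ elements. The degree of $P$ in $\tau$ is $2k>k+1$, so $\pi_P$ is injective on $W$. Hence the group
$A=\Mat_2(K)/\pi_P(W)$ has $q^{2k-1}$ elements.

We can now define the graph $G$. Each of its parts is a copy of $K^2\times A$, where the elements of $K^2$ are column vectors.
A left vertex $(x,a)$ is adjacent to a right vertex $(y,b)$ if
\[
  xy\tp\equiv a+b \pmod{\pi_P(W)}.
\]
Each part has $q^{4k-1}$ vertices. Since $x$, $y$ and either of $a,b$ determine the other, $G$ is $q^{2k}$-regular.

Let $\Lambda$ be the bipartite graph on two copies of $K^2\setminus\{0\}$ in which a left vertex $x$ is adjacent to a right vertex $y$
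if $xy\tp\in\pi_P(W)$.

\begin{lemma}\label{lem:link}
The link of every edge of $G$ is isomorphic to $\Lambda$.
\end{lemma}
\begin{proof}
Consider an edge joining $(x_0,a_0)$ to $(y_0,b_0)$. Its link has one left vertex $(x,a)$ for each $x\neq x_0$,
with $a\equiv xy_0\tp-b_0$. It has one right vertex $(y,b)$ for each $y\neq y_0$, with $b\equiv x_0y\tp-a_0$.
As $a_0+b_0\equiv x_0y_0\tp$, these two vertices are adjacent precisely when $(x-x_0)(y-y_0)\tp\equiv 0$.
\end{proof}

It remains to bound the girth of $\Lambda$. The \emph{label} of an edge $xy$ of $\Lambda$ is the unique $g\in W$
with $\pi_P(g)=xy\tp$. The next two lemmas describe the label of one edge, and the labels of two incident edges.

\begin{lemma}\label{lem:label}
Every label $g$ satisfies $g(0)\neq 0$, $\deg g=k+1$, and $N(g)=N\bigl(g(0)\bigr)PL$.
\end{lemma}
\begin{proof}
The matrix $\pi_P(g)$ has rank one, so $g\neq0$ and $P\mid N(g)$. Suppose $g(0)=0$. Then $[\tau^{k+1}]g=0$ as well, and so
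$g=h\tau$ with $h\neq 0$ and $\deg h\leq k-1$. In that case $N(g)=TN(h)$, where $N(h)$ is non-zero of degree less than $k$.
This contradicts $P\mid N(g)$.

Thus $g(0)\neq 0$ and $\deg g=k+1$. By \eqref{eq:ends}, the polynomial $N(g)/N(g(0))$ is monic of degree $k+1$, with constant term $1$.
Its quotient by $P$ is therefore $T+1/P(0)=L$.
\end{proof}

\begin{lemma}\label{lem:turn}
Let $g$ and $h$ be the labels of two distinct edges of $\Lambda$.
\begin{enumerate}
\item If the edges share their right vertex, then $hg^*$ is divisible by $P$ but not by $L$.
\item If the edges share their left vertex, then $g^*h$ is divisible by $P$ but not by $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case $\pi_P(g)=xy\tp$ and $\pi_P(h)=x'y\tp$ with $x\neq x'$, so $g\neq h$.
From $\pi_P(g)\pi_P(g^*)=0$ we get $y\tp\pi_P(g^*)=0$. Hence $\pi_P(hg^*)=0$, which means that $P$ divides $hg^*$.

Suppose that $L$ divides $hg^*$ too. Since $P$ and $L$ are coprime, $hg^*=PLz$ for some $z\in R$. Both $hg^*$ and $PL$
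have degree $2k+2$ in $\tau$, so $z$ is a non-zero constant. Multiplying by $g$ on the right and using
Lemma~\ref{lem:label}, we find that $h=\lambda g$ for some $\lambda\in\F_{q^2}$. The constant and leading
coefficients of this equation are
\begin{equation}\label{eq:lambda}
  h(0)=\lambda\, g(0),\qquad \overline{h(0)}=\lambda\,\overline{g(0)} .
\end{equation}
They imply that $\lambda=\bar\lambda$. So $g(0)$ and $h(0)$ are non-zero elements of $S$ that are proportional over $\F_q$.
This forces $\lambda=1$ and $g=h$, a contradiction.

In the second case $\pi_P(g)=xy\tp$ and $\pi_P(h)=x(y')\tp$ with $y\neq y'$. Now $\pi_P(g^*)\pi_P(g)=0$ gives $\pi_P(g^*)x=0$, and so
$P$ divides $g^*h$. If $L$ does as well, then multiplying by $g$ on the left gives $h=g\lambda$ for some $\lambda\in\F_{q^2}$.
As $k+1$ is even, $\lambda$ commutes with $\tau^{k+1}$. So \eqref{eq:lambda} holds again, and leads to the same contradiction.
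\end{proof}

We now multiply the labels around a cycle. This produces a non-zero element of $R$ whose norm has too many factors.

\begin{lemma}\label{lem:girth}
The graph $\Lambda$ has no cycle of length at most $2k$.
\end{lemma}
\begin{proof}
Suppose $x_1y_1x_2y_2\dots x_\ell y_\ell$ is a cycle with $2\leq\ell\leq k$, where the $x_i$ are on the left.
Put $x_{\ell+1}=x_1$. Let $g_i$ be the label of $x_iy_i$, and let $h_i$ be the label of $x_{i+1}y_i$. By Lemma~\ref{lem:turn},
\[
  u_i=\frac{h_ig_i^*}{N\bigl(g_i(0)\bigr)P}
\]
is an element of $R$. By Lemma~\ref{lem:label} it satisfies
\begin{equation}\label{eq:step}
  u_ig_i=Lh_i .
\end{equation}
Let $\mu_i=h_i(0)/g_i(0)$. Comparing the degrees, the extreme coefficients, and the norms of the two sides of \eqref{eq:step}, we obtain
\begin{equation}\label{eq:u}
  \deg u_i=2,\qquad u_i(0)=c\mu_i,\qquad [\tau^2]u_i=\bar\mu_i,\qquad N(u_i)=N(\mu_i)L^2 .
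\end{equation}
Define
\[
  u=u_\ell\dotsm u_2u_1,\qquad w=u+L^\ell,\qquad \mu=\mu_1\mu_2\dotsm\mu_\ell .
\]

We first show that $w\neq 0$. Apply $\pi_L$ to the sequence
\[
  h_\ell,\ g_\ell^*,\ h_{\ell-1},\ g_{\ell-1}^*,\ \dotsc,\ h_1,\ g_1^* .
\]
By Lemmas~\ref{lem:matrix} and~\ref{lem:label}, each of the resulting $2\times 2$ matrices is singular. By Lemma~\ref{lem:turn},
the product of any two consecutive ones is non-zero. If we write the $j$'th matrix as $v_jz_j\tp$, this says that
all the vectors $v_j,z_j$ and all the scalars $z_j\tp v_{j+1}$ are non-zero. So the product of all $2\ell$ matrices is non-zero.
That product is a scalar multiple of $\pi_L(u)$, and hence $\pi_L(w)=\pi_L(u)\neq 0$.

Next we find factors of $N(w)$. Applying $\pi_P$ to \eqref{eq:step} gives
$\pi_P(u_i)x_iy_i\tp=L(\omega)x_{i+1}y_i\tp$, and so $\pi_P(u_i)x_i=L(\omega)x_{i+1}$. Going once around the cycle,
we get $\pi_P(u)x_1=L(\omega)^\ell x_1$, that is, $\pi_P(w)x_1=0$. Thus $P$ divides $N(w)$ by Lemma~\ref{lem:matrix}.
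Furthermore, \eqref{eq:shift} and \eqref{eq:u} show that
\[
  N(w)=N(\mu)L^{2\ell}+L^\ell(u+u^*)+L^{2\ell}
\]
is divisible by $L^\ell$.

So $N(w)$ is a non-zero multiple of $PL^\ell$, which has degree $k+\ell$ in $T$. On the other hand,
$w$ has degree at most $2\ell$ in $\tau$, and so $N(w)$ has degree at most $2\ell$ in $T$. It follows that $\ell=k$, and that
\[
  N(w)=\alpha PL^k\qquad\text{for some non-zero }\alpha\in\F_q .
\]
By \eqref{eq:u} we have $[\tau^{2k}]w=\bar\mu+1$ and $w(0)=c^k(\mu+1)$. In view of \eqref{eq:ends}, the
leading and constant coefficients of the last displayed equation are
\[
  N(\mu+1)=\alpha,\qquad c^{2k}N(\mu+1)=\alpha P(0)c^k=\alpha c^{k-1}.
\]
Hence $c^{k+1}=1$, contrary to \eqref{eq:c}.
\end{proof}

Lemmas~\ref{lem:link} and~\ref{lem:girth} show that every link in $G$ has girth greater than $2k$.
This proves Theorem~\ref{thm:main}.\medskip

\begin{remark}
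To exclude the cube itself, one would also have to exclude hexagons between the neighborhoods of two \emph{non-adjacent} vertices in different parts.
For such a pair, the computation in Lemma~\ref{lem:link} replaces $\pi_P(W)$ by one of its other cosets. In a typical coset
the labels have degree $2k-1$, so Lemma~\ref{lem:label} fails for them. We have no reason to believe that $G$ is cube-free.
\end{remark}

\begin{thebibliography}{10}

\bibitem{bohman_keevash}
Tom Bohman and Peter Keevash.
\newblock The early evolution of the {$H$}-free process.
\newblock {\em Invent. Math.}, 181:291--336, 2010.

\bibitem{bondy_simonovits}
J.~A. Bondy and M.~Simonovits.
\newblock Cycles of even length in graphs.
\newblock {\em J. Combin. Theory Ser. B}, 16:97--105, 1974.

\bibitem{brown}
W.~G. Brown.
\newblock On graphs that do not contain a {T}homsen graph.
\newblock {\em Canad. Math. Bull.}, 9:281--285, 1966.

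\bibitem{bukh}
Boris Bukh.
\newblock Random algebraic construction of extremal graphs.
\newblock {\em Bull. Lond. Math. Soc.}, 47:939--945, 2015.

\bibitem{bukh_conlon}
Boris Bukh and David Conlon.
\newblock Rational exponents in extremal graph theory.
\newblock {\em J. Eur. Math. Soc.}, 20:1747--1757, 2018.

\bibitem{rational}
David Conlon, Oliver Janzer, Tao Jiang, Jaehoon Kim, Joonkyung Lee, Hong Liu, Sean Longbrake, and Liana Yepremyan.
\newblock A proof of the rational exponents conjecture.
\newblock arXiv:2610.18713, 2026.

\bibitem{erdos_simonovits}
P.~Erd{\H{o}}s and M.~Simonovits.
\newblock Some extremal problems in graph theory.
\newblock In {\em Combinatorial Theory and its Applications, I (Proc. Colloq., Balatonf\"ured, 1969)}, pages 377--390. North-Holland, Amsterdam, 1970.

\bibitem{furedi}
Zolt{\'a}n F{\"u}redi.
\newblock New asymptotics for bipartite {T}ur\'an numbers.
\newblock {\em J. Combin. Theory Ser. A}, 75:141--144, 1996.

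\bibitem{furedi_simonovits}
Zolt{\'a}n F{\"u}redi and Mikl{\'o}s Simonovits.
\newblock The history of degenerate (bipartite) extremal graph problems.
\newblock In {\em Erd\H{o}s Centennial}, volume~25 of {\em Bolyai Soc. Math. Stud.}, pages 169--264. Springer, 2013.

\bibitem{janzer}
Oliver Janzer.
\newblock Disproof of a conjecture of {E}rd{\H{o}}s and {S}imonovits on the {T}ur\'an number of graphs with minimum degree 3.
\newblock {\em Int. Math. Res. Not.}, 2023(10):8478--8494, 2023.

\bibitem{livinsky}
Ivan Livinsky.
\newblock A lower bound for the {T}ur\'an number of {$K_{3,5}$}.
\newblock arXiv:2612.09946, 2026.

\bibitem{lps}
A.~Lubotzky, R.~Phillips, and P.~Sarnak.
\newblock Ramanujan graphs.
\newblock {\em Combinatorica}, 8:261--277, 1988.

\bibitem{margulis}
G.~A. Margulis.
\newblock Explicit group-theoretic constructions of combinatorial schemes and their applications in the construction of expanders and concentrators.
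\newblock {\em Problems Inform. Transmission}, 24:39--46, 1988.

\bibitem{morgenstern}
Moshe Morgenstern.
\newblock Existence and explicit constructions of {$q+1$} regular {R}amanujan graphs for every prime power {$q$}.
\newblock {\em J. Combin. Theory Ser. B}, 62:44--62, 1994.

\bibitem{sheekey}
John Sheekey.
\newblock New semifields and new {MRD} codes from skew polynomial rings.
\newblock {\em J. Lond. Math. Soc. (2)}, 101:432--456, 2020.

\end{thebibliography}

\end{document}
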